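\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfX}{\mathfrak{X}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\gr}{\operatorname{gr}}
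\newcommand{\reg}{\mathrm{reg}}

\begin{document}
\title{Symplectic cones are determined by the formal neighborhood of one leaf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the equivariant Darboux-Weinstein theorem, the formal neighborhood of a free $\bC^\times$-orbit in a conical symplectic singularity remembers only a transverse slice and a dimension.

We prove that the formal neighborhood of any symplectic leaf of positive dimension remembers the entire cone, up to a finite cover. Namely, every homogeneous formal function along the leaf is a regular function on an explicit finite quasi-\'etale cover.

As an application, we obtain a global Darboux-Weinstein theorem. If the boundary of a leaf has codimension at least four, and its slice has no continuous symplectic symmetries commuting with dilations, then the cone is a finite quotient of a product of covers of the leaf closure and the slice. We also give consequences for reflexive modules and for quantizations.
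\end{abstract}

\section{Introduction}
By a \emph{symplectic cone} we mean an affine symplectic singularity $X$, in the sense of \cite{Bea}, with a contracting $\bC^\times$-action for which the symplectic form is homogeneous. Examples include normalized nilpotent orbit closures, quiver and hypertoric varieties, and linear quotient singularities. By \cite[Theorem 2.3]{Kal}, $X$ has finitely many symplectic leaves, and at each point it is formally the product of the leaf and a slice.

Schedler \cite{Sch} extended this decomposition from a point to a free orbit $\bC^\times\cdot x$, and showed that the formal neighborhood of the orbit is determined by the slice and by $\dim X$. He asked whether the slices are conical, and, at the end of his paper, how the decomposition varies as the orbit moves through the leaf. The first question is a form of a conjecture of Kaledin. Following Namikawa and Odaka \cite{NO}, that conjecture was proved by Xu and Zhuang \cite{XZ}, and Odaka \cite{Oda} then showed that every symplectic singularity is a hyperk\"ahler cone. These results describe $X$ near one point of a leaf. The present paper is about the neighborhood of the whole leaf, which turns out to behave in the opposite way: it contains all of $X$.

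To state this, let $\Gamma=\pi_1(X^\reg)$, which is finite by \cite{Bra}, and let $\tilde X\to X$ be the corresponding finite normal cover. We call $\tilde X$ the \emph{universal cover} of $X$. For a connected, locally closed, $\bC^\times$-stable subvariety $Z\subseteq X$, let
\[
\cR(X,Z):=\bigoplus_{d\in\bZ}H^0(\hat X_Z,\cO)_d
\]
be the ring spanned by the homogeneous functions on the formal neighborhood of $Z$. Choose a connected component $\tilde Z$ of the preimage of $Z$ in $\tilde X$, and let $\Gamma_Z\subseteq\Gamma$ be its stabilizer. Then $\hat X_Z$ is the quotient by $\Gamma_Z$ of the formal neighborhood of $\tilde Z$, so $\cO(\tilde X)^{\Gamma_Z}\subseteq\cR(X,Z)$.

\begin{theorem}\label{t:main}
Let $X$ be a symplectic cone and $L$ a symplectic leaf of positive dimension.
\begin{enumerate}
\item[(i)] We have $\cR(X,L)=\cO(\tilde X)^{\Gamma_L}$. In particular, if $X^\reg$ is simply connected, then every homogeneous formal function along $L$ is a regular function on $X$.
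\item[(ii)] If $(X',L')$ is another such pair and $\hat X_L\cong\hat X'_{L'}$ equivariantly, then $\tilde X\cong\tilde X'$. If the first isomorphism is Poisson, so is the second.
\end{enumerate}
\end{theorem}

No symplectic resolution is assumed, and $L$ can be a surface in a cone of any dimension. Note that even the finite-dimensionality of $\cR(X,L)_d$ is not clear in advance, since $L$ need not be closed in $X\setminus\{0\}$ and in general consists of singular points.

The main idea is to replace the punctured complex line $\bC^\times\cdot x$ of \cite{Sch} by a punctured \emph{quaternionic} line $\bH^\times\cdot x$. We show that these lines exist through all points and never leave a leaf (Theorem \ref{t:action}), and that the formal neighborhood of a single one already determines $\tilde X$ (Theorem \ref{t:line}).

Our second theorem says when the Darboux-Weinstein decomposition is global. Here we use the \emph{canonical grading} of a symplectic cone, recalled in \S\ref{ss:statements}, for which the symplectic form has degree two. Let $S$ be the slice to $L$, with its canonical grading. The normalization of $\bar L$ is again a symplectic cone \cite[Theorem 2.3]{Kal}. Let $Y$ be its universal cover and $Y^\circ\subseteq Y$ the preimage of $L$. Thus $Y^\circ\to L$ is the topological universal cover, and it is finite. Let $\mfX$ be the corresponding \'etale cover of $\hat X_L$, taken in the analytic category.

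\begin{theorem}\label{t:split}
Let $X$ be a symplectic cone with its canonical grading, and $L$ a leaf of positive dimension.
\begin{enumerate}
\item[(i)] If there is a $\bC^\times$-Poisson isomorphism $\mfX\cong Y^\circ\times\hat S$, then there is an isomorphism of graded Poisson varieties
\[
\tilde X\cong Y\times\tilde S.
\]
\item[(ii)] The hypothesis of (i) holds whenever $\cO(S)_2=0$ and $\bar L\setminus L$ has codimension at least four in $\bar L$.
\end{enumerate}
\end{theorem}

The space $\cO(S)_2$ is the Lie algebra of graded Poisson automorphisms of $S$. It vanishes, for instance, for Kleinian singularities of types $D$ and $E$. So (ii) deduces a global splitting from one slice and the dimensions of the leaves. In particular:

\begin{corollary}
Let $X$ be a symplectic cone.
\begin{enumerate}
\item[(i)] If $X$ has a codimension-two leaf of type $D$ or $E$ whose closure contains no leaf of codimension four in $X$, then $X$ is a finite quotient of a product $Y\times\bC^2$.
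\item[(ii)] If $\tilde X$ is not a product of two cones of positive dimension, then the slice to every minimal nonzero leaf $L$ with $4\le\dim L<\dim X$ has a positive-dimensional group of graded Poisson automorphisms.
\end{enumerate}
\end{corollary}

Theorem \ref{t:main} belongs to the tradition of Lefschetz theorems for formal functions. Hironaka and Matsumura \cite{HM} treat subvarieties of projective spaces, and Hartshorne \cite{Har} treats local complete intersections with ample normal bundle in smooth varieties. Neither setting includes a singular leaf. In place of ampleness we use the twistor description of hyperk\"ahler metrics \cite{HKLR}, and the method by which Nomizu extended Killing fields \cite{Nom}.

The existence of the $\bH^\times$-action on the smooth locus was conjectured in \cite[Conjecture 4.11]{NO} and proved there under additional hypotheses \cite[Theorem 6.16]{NO}; for isolated singularities see also \cite[Proposition 2.1]{LL}. For us it is a tool, and we prove the general form that we need in \S\ref{s:lines}. (A preprint of Liu cited in \cite{Oda}, which we have not seen, may overlap with this step.) The analytic results that we quote, some from recent preprints, are stated as Theorems \ref{t:odaka} and \ref{t:ke}.

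We do not settle Namikawa's variant of the questions in \cite{Sch}, in which $X$ is not assumed to be a symplectic singularity. Our proof is also not effective, which suggests:

\begin{question}
Is $\tilde X$ determined by a neighborhood of $L$ of finite order, with the order bounded in terms of $\bar L$ and $S$?
\end{question}

Theorem \ref{t:main} is proved in \S\ref{s:formal}, along with its consequences for modules and quantizations. Theorem \ref{t:split} is proved in \S\ref{s:split}.

\subsection{Linear quotients and the nilpotent cone of $E_8$}
Let $X=V/\Gamma$, for $\Gamma<\Sp(V)$ finite, and let $L$ be the leaf attached to a parabolic subgroup $\Gamma_0$ with $V^{\Gamma_0}\neq0$. Then $\tilde X=V$, the group $\Gamma_L$ is the normalizer $N(\Gamma_0)$, and $\cR(X,L)=\cO(V)^{N(\Gamma_0)}$. So the cover in Theorem \ref{t:main} cannot be omitted.

Next let $X$ be the nilpotent cone of $E_8$, for which $\Gamma$ is trivial. Theorem \ref{t:main} recovers $X$ from the formal neighborhood of any nonzero orbit. Since $\cO(X)$ is generated by a simple Lie algebra, $X$ is not a product, and so both hypotheses of Theorem \ref{t:split}.(ii) are needed. Indeed, the subregular orbit has $\cO(S)_2=0$, but its boundary has codimension two. The minimal orbit has boundary of codimension $58$, but $\cO(S)_2=\mathfrak e_7$.

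\subsection{Conventions}
We work over $\bC$, and $\dim X=2n$. The symplectic form is $\omega$, the Poisson bivector is $\pi$, and $\Eu$ is the Euler vector field. We identify the quaternions $\bH$ with $\bC^2$, with coordinates $z,w$, using left multiplication by $I$; the unit quaternions form $\Sp(1)$. The letters $c,C$ denote positive constants which may change from line to line.

We use two consequences of normality. First, the completion of a normal affine variety along a connected closed subset is a normal domain. Hence a formal function along a connected subvariety is determined by its image in one completed local ring. Second, a dense Zariski open subset is connected near every point in the classical topology. Hence a locally bounded continuous map from it to $\bC^m$ has connected cluster sets, and extends continuously as soon as these sets are finite.

\section{Quaternionic lines}\label{s:lines}
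\subsection{Statements}\label{ss:statements}
Our starting point is the following.

\begin{theorem}[{\cite{XZ}; \cite[Corollary 1.3, Lemma 2.1, \S2.3]{Oda}}]\label{t:odaka}
Every germ of a symplectic singularity is analytically isomorphic, with its symplectic form, to the germ at the vertex of an affine symplectic singularity $X$ which has a grading by nonnegative real numbers, with $\cO(X)_0=\bC$, and the following properties. Set $U=X^\reg\setminus\{0\}$, and let $\sigma=(\sigma_1,\ldots,\sigma_l)$ generate the ideal of $X\setminus U$.
\begin{enumerate}
\item[(i)] $U$ carries a hyperk\"ahler cone metric $g$, with radius $r$ and complex structures $I,J,K$. Here $I$ is the given complex structure, $\omega=\omega_J+i\omega_K$, and $r\partial_r$ acts on $\cO(X)_d$ by $d$. The grading defines the unique valuation at $0$ of log discrepancy $2n$ which minimizes the normalized volume.
\item[(ii)] The K\"ahler potential $r^2/2$ extends to a locally bounded plurisubharmonic function on $X$. Up to bounded factors, $r$ agrees with a continuous proper function on $X$ vanishing only at $0$.
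\item[(iii)] For each $f\in\cO(X)$, we have $|df|_g\le C|\sigma|^{-C}$ on $\{1\le r\le2\}\subseteq U$.
\end{enumerate}
\end{theorem}

Part (iii) is the polynomial lower bound on the eigenvalues of $g$ near the singular locus. We call this grading \emph{canonical}. For the rest of the section, $X$ is as in the theorem.

For an imaginary quaternion $v$, let $\xi_v=v(r\partial_r)$. Since $\nabla(r\partial_r)$ is the identity, these are Killing fields of length $|v|r$ which preserve $r$. Together with $r\partial_r$, they define an infinitesimal action of $\bH^\times$ on $U$. Wherever the action is defined, $q\mapsto q\cdot x$ is holomorphic on $\bC^2$, and $x\mapsto q\cdot x$ is a homothety which is holomorphic from the complex structure $I_q:=q^{-1}Iq$ to $I$. The fields $r\partial_r$ and $\xi_I$ come from the grading, so they are complete. The others could a priori run into the singular locus.

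\begin{theorem}\label{t:action}
\begin{enumerate}
\item[(i)] The infinitesimal action integrates to an action of $\bH^\times$ on a dense open subset of $U$. In particular, the canonical grading is by integers.
\item[(ii)] The action extends continuously to $X$. For every $x\in X$, the orbit map extends to a $\bC^\times$-equivariant morphism $\phi_x:\bC^2\to X$.
\item[(iii)] Every symplectic leaf is stable under $\bH^\times$.
\end{enumerate}
\end{theorem}

For $x\neq0$ the morphism $\phi_x$ is finite, so $\bH^\times\cdot x$ is a closed irreducible surface in $X\setminus\{0\}$. We call it the \emph{quaternionic line} through $x$. The reader who accepts Theorem \ref{t:action} can go directly to \S\ref{s:formal}.

\subsection{Proof of Theorem \ref{t:action}.(i)}
Put $\Psi=\log|\sigma|^2$, $B=\{1<r<2\}\subseteq U$, and $B_t=B\cap\{-2t<\Psi<-t\}$. The next lemma is in the spirit of the cutoff estimates of \cite[\S2]{Oda}.

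\begin{lemma}\label{l:energy}
As $t\to\infty$, $\int_{B_t}|\nabla\Psi|^2=o(t)$.
\end{lemma}
\begin{proof}
Pull everything back to a resolution which is an isomorphism over $U$ and makes the ideal $(\sigma)$ principal. There $dd^c\Psi$ is the sum of a smooth form and the current of an exceptional divisor $D$. Let $T=(dd^cr^2)^{2n-1}$. By \cite[III, \S\S3--4]{Dem}, $\Psi$ is locally integrable with respect to $T$, so $T$ puts no mass on $D$. Moreover, $dd^c\Psi\wedge T$ is continuous under decreasing approximation of $r^2$. Approximate $r^2$ locally on $X$ by smooth plurisubharmonic functions. Since the image of $D$ has dimension at most $2n-2$, we get $[D]\wedge T=0$. Thus the measure $dd^c\Psi\wedge T$ is carried by $U$.

Let $\gamma_t$ be the convex $C^1$ function which is the identity on $[-t,\infty)$, has second derivative $1/t$ on $(-2t,-t)$, and is constant below $-2t$. Then
\[
dd^c\gamma_t(\Psi)\wedge T=\gamma_t'(\Psi)\,dd^c\Psi\wedge T+t^{-1}\mathbf 1_{\{-2t<\Psi<-t\}}\,d\Psi\wedge d^c\Psi\wedge T.
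\]
By dominated convergence, the left side tends weakly to $dd^c\Psi\wedge T$. So does the first term on the right, since that measure is carried by $U$. Hence the last term tends weakly to zero. As $B$ is relatively compact in the resolution, the lemma follows.
\end{proof}

Let $\mfp=\bR J\oplus\bR K$. For $x\in B$, let $A_x\subseteq\mfp$ be the open set of $v$ for which the trajectory of $\xi_v$ from $x$ exists up to time one, and let $e_x(v)$ be its endpoint. The exponential map of $\Sp(1)$ does not increase lengths, so $|de_x|\le2$. We claim that $A_x=\mfp$ for almost every $x$.

For $\rho>0$, put
\[
\mathcal E_t(x)=\int_{v\in A_x,\ |v|<\rho}\bigl(\mathbf 1_{B_t}|\nabla\Psi|^2\bigr)(e_x(v))\,dv.
\]
For fixed $v$, the map $x\mapsto e_x(v)$ is injective and volume-preserving on its domain. By Fubini's theorem and Lemma \ref{l:energy}, $\int_B\mathcal E_t=o(t)$. By Fatou's lemma,
\begin{equation}\label{e:liminf}
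\liminf_{t\to\infty}\mathcal E_t(x)/t=0\quad\text{for almost every }x.
\end{equation}

Suppose that $v_0\in\mfp\setminus A_x$ has minimal norm, and that $|v_0|<\rho$. The trajectory of $\xi_{v_0}$ leaves every compact subset of $U$ while $r$ stays constant, so $\sigma$ tends to zero along it. By Theorem \ref{t:odaka}.(iii), a high power of $|\sigma|$ has bounded gradient on $B$. Hence, on the disk $|v|<|v_0|$, the function $\psi=\Psi\circ e_x$ satisfies
\[
\psi(v)\le c\log|v-v_0|+C.
\]
Consider the segments of length $|v_0|$ issuing from $v_0$ at an angle at most $\pi/4$ with the inward radius. For large $t$, we have $\psi>-t$ at their far ends, and $\psi<-2t$ within distance $e^{-Ct}$ of $v_0$. On each segment, with arclength $s$ measured from $v_0$, the Cauchy-Schwarz inequality gives
\[
t^2\le\int_{\{-2t<\psi<-t\}}|\partial_s\psi|^2\,s\,ds\cdot\int_{e^{-Ct}}^{|v_0|}\frac{ds}{s}.
\]
Integrating over the angle yields $\mathcal E_t(x)\ge ct$. By \eqref{e:liminf}, for $\rho=1,2,\ldots$, this happens only on a null set. This proves the claim.

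Now let $A_x=\mfp$, and let $\Delta\subseteq\mfp$ be the closed disk of radius $\pi/2$. On $\Delta\times\bR$ consider the maps
\[
\mu(v,\theta)=e^{\theta I}e^v\in\Sp(1),\qquad\nu(v,\theta)=\exp(\theta\xi_I)\,e_x(v)\in U.
\]
The pair $(\mu,\nu)$ maps into one leaf of the foliation of $\Sp(1)\times U$ defined by the infinitesimal action. These leaves are \'etale over $\Sp(1)$, so $\nu$ is constant along any path on which $\mu$ is constant. For $v\in\partial\Delta$, such a path joins $(v,\theta)$ to $(v,\theta+2\pi)$. Since $\exp(2\pi\xi_I)$ commutes with all the fields $\xi_v$, it follows that $\nu$ has period $2\pi$ in $\theta$ everywhere. The map $\mu:\Delta\times\bR/2\pi\bZ\to\Sp(1)$ is surjective, and its fibers are points or circles. So $\nu$ descends to an orbit map $\Sp(1)\to U$.

The set of points admitting such an orbit map is open and stable under dilations, and we have shown that it is dense. This proves (i). \qed

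\subsection{The K\"ahler-Einstein quotient}
If $n=1$, the level sets of $r$ in $U$ are compact and the rest of Theorem \ref{t:action} is clear. Assume $n\ge2$. An element of $\bC^\times$ which fixes a divisor pointwise must then preserve $\omega$, and so acts trivially. Hence $W=(X\setminus\{0\})/\bC^\times$ is a klt Fano variety, with no boundary divisor. By Theorem \ref{t:odaka}.(ii), $g$ induces a K\"ahler-Einstein metric $g_W$ on $W$ with bounded potentials. If $\tau$ is a local nonvanishing holomorphic function of degree one, then
\begin{equation}\label{e:cone}
g=r^2\bigl(|d\log\tau+\partial\varphi|^2+g_W\bigr),\qquad\varphi=\log(r^2/|\tau|^2).
\end{equation}
Fix an even integer $a$ such that $\cO(X)_a$ generates $\cO(X)^{\mu_a}$, where $\mu_a\subseteq\bC^\times$ is the group of $a$-th roots of unity. For $k$ divisible by $a$, an element $s\in\cO(X)_k$ is a section of a line bundle on $W$, with pointwise norm $\|s\|=|s|/r^k$.

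We use the following theorem. The RCD property is due to Guo, Song and Sturm. The remaining statements are the Donaldson-Sun construction of Gaussian sections, which Sz\'ekelyhidi carried out for singular K\"ahler-Einstein spaces having this property.

\begin{theorem}[{\cite[Theorem 1.1]{GSS}, \cite[\S3]{Sze}, after \cite{DS}}]\label{t:ke}
\leavevmode
\begin{enumerate}
\item[(i)] The metric completion of $W^\reg$ is a noncollapsed RCD space, naturally homeomorphic to $W$. Bounded holomorphic functions satisfy the scale-invariant interior gradient estimate. In the metric $kg_W$, a section $s\in\cO(X)_k$ and its covariant derivative are bounded by a fixed multiple of its $L^2$-norm.
\item[(ii)] For every $p\in W$, there are multiples $k_i\to\infty$ of $a$ and sections $s_i\in\cO(X)_{k_i}$ with the following properties. The spaces $(W,k_ig_W,p)$ converge to a metric cone $C_p$, with radius $\rho$. The K\"ahler structures converge smoothly over a dense open subset whose complement has zero capacity. Finally, $\|s_i\|^2\to e^{-\rho^2}$ locally uniformly.
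\end{enumerate}
\end{theorem}

Call a function on a cone \emph{linear} if it is homogeneous of degree one and its differential is parallel on the smooth part.

\begin{lemma}\label{l:blowup}
Let $x\in X\setminus\{0\}$ be a point whose stabilizer in $\bC^\times$ acts trivially on $X$, and let $p\in W$ be its image. Along a subsequence, $(X,k_ig,x)$ converges to $\bC\times C_p$, smoothly on the smooth part. Every holomorphic linear function on $\bC\times C_p$ is a locally uniform limit of holomorphic functions defined near $x$.
\end{lemma}
\begin{proof}
We may assume $r(x)=1$. Take $\tau=s_i^{1/k_i}$ in \eqref{e:cone}. On balls of radius $O(k_i^{-1/2})$ we have $|\partial\varphi|=O(k_i^{-1/2})$. So $(\log\tau,\operatorname{pr}_W)$ identifies $X$ near $x$ with $\bC\times W$, holomorphically and with distortion tending to one. This gives the convergence, and the last assertion for the coordinate on $\bC$.

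Let $\ell$ be a holomorphic linear function on $C_p$. Choose a cutoff $\beta$, compactly supported in the smooth part and equal to one on a large compact subset of it, such that $\int|\nabla\beta|^2|\ell|^2e^{-\rho^2}$ is small. Transplant $\beta\ell$ to $W$. For large $i$, $\bar\partial(\beta\ell s_i)$ is small in $L^2$. By H\"ormander's estimate on $W^\reg$, the section $\beta\ell s_i$ is $L^2$-close to some $s_i'\in\cO(X)_{k_i}$. Now let the cutoff improve, pass to a diagonal subsequence, and apply the gradient bound of Theorem \ref{t:ke}.(i). We get $s_i'/s_i\to\ell$ locally uniformly.
\end{proof}

\subsection{Proof of Theorem \ref{t:action}.(ii) and (iii)}
Let $f\in\cO(X)_d$. For $x$ in the dense open set of (i), the function $q\mapsto f(q\cdot x)$ is holomorphic on $\bC^2\setminus\{0\}$ and homogeneous, so it lies in $\bC[z,w]_d$. Its coefficients are universal combinations of derivatives of $f$ at $x$ along the fields $\xi_v$. They therefore extend smoothly to $U$. By continuity, we obtain a graded homomorphism $\cO(X)\to\bC[z,w]$, that is, a morphism $\phi_x$, for every $x\in U$. Write $\Phi_q(x)=\phi_x(q)$.

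Let $q\in\Sp(1)$ and $f\in\cO(X)_a$. By Theorem \ref{t:ke}.(i), $f$ has bounded gradient where $r$ is bounded. So does $f\circ\Phi_q$, since $\Phi_q$ is an isometry on a dense open set. By \eqref{e:cone}, $(X\setminus\{0\})/\mu_a$ is locally bi-Lipschitz to $\bC\times W$. Hence the elementary symmetric functions of the $\mu_a$-translates of $f\circ\Phi_q$ extend continuously to $X\setminus\{0\}$. Thus $\Phi_q$ has finite cluster sets, and extends continuously to $X$; at the vertex we use that it preserves $r$. Since $\Phi_q$ is polynomial in $q$, the extension is jointly continuous, and it is an action by density. This proves (ii).

For (iii), it suffices to show that the closure of each leaf $L\neq\{0\}$ is stable. This closure is the preimage of a leaf closure in $X/\{\pm1\}$, so we may assume that $-1$ acts trivially. An element of $\bC^\times$ fixing $L$ pointwise preserves its symplectic form. Hence a general point $x\in L$ has stabilizer $\{\pm1\}$, and so do all nearby points. We claim that
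\begin{equation}\label{e:rank}
\rk\pi(x)\ge\rk\pi(q\cdot x)\quad\text{for $q\in\Sp(1)$ near $1$.}
\end{equation}
All other leaves passing near $x$ have larger dimension than $L$, so \eqref{e:rank} gives $q\cdot x\in L$ for such $q$. Then $\phi_x(\bC^2)\subseteq\bar L$, and $\bar L$ is stable by continuity.

To prove \eqref{e:rank}, let $2m=\rk\pi(q\cdot x)$. The map $X\to X/\mu_a$ is \'etale at $q\cdot x$. So there are $f_1,\ldots,f_{2m}\in\cO(X)_a$ for which the matrix $M=(\{f_j,f_l\}(q\cdot x))$ is invertible. The functions $h_j=f_j\circ\Phi_q$ are Lipschitz near $x$. They are $I_q$-holomorphic on $U$, hence harmonic.

Write $T^*U\otimes\bC=E\otimes\bC^2$ as usual, with $E$ a symplectic bundle. The bivectors $\pi$ and $\Phi_q^*\pi$ are each the product of the form on $E$ and the square of a constant linear form on $\bC^2$. The differentials $dh_j$ all lie in $E\otimes\eta$, for one $\eta\in\bC^2$. Therefore
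\begin{equation}\label{e:bracket}
\pi(dh_j,dh_l)=\kappa(q)\,\{f_j,f_l\}\circ\Phi_q,
\end{equation}
where the constant $\kappa(q)$ is nonzero for $q$ near $1$.

Now rescale as in Lemma \ref{l:blowup}. Along a subsequence, $k_i^{1/2}(h_j-h_j(x))$ converges to a Lipschitz function $h_j^\infty$ on $\bC\times C_p$. It is harmonic off a set of zero capacity, hence harmonic. It is therefore linear, by separation of variables and the Lichnerowicz-Obata theorem on the link \cite{Ket}. Contracting the parallel form $\partial h_j^\infty$ with the radial field gives a holomorphic linear function $\ell_j$ with $d\ell_j=\partial h_j^\infty$. Choose holomorphic functions $\ell_{j,i}\to\ell_j$ as in the lemma.

The holomorphic functions $k_i^{-1}\{\ell_{j,i},\ell_{l,i}\}$ are uniformly bounded on rescaled balls around $x$, by the gradient estimate. By the same estimate, they are uniformly Lipschitz. On the smooth part of the cone they converge to the constants $\kappa(q)M_{jl}$, by \eqref{e:bracket} and the continuity of $\Phi_q$. So their values at $x$ converge to these constants as well. Thus $\rk\pi(x)\ge2m$, as claimed. \qed

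\section{Formal functions}\label{s:formal}
\subsection{Main results}
Let $X$ be as in Theorem \ref{t:odaka}, and let $\tilde U\subseteq\tilde X$ be the preimage of $U$. It is a simply connected hyperk\"ahler manifold whose complement has codimension at least two. Since $\bH^\times$ is simply connected, its action on $U$ lifts to $\tilde U$. The lift has finite cluster sets, so it extends continuously to $\tilde X$. As before, the orbit maps are equivariant morphisms $\phi_x:\bC^2\to\tilde X$.

\begin{theorem}\label{t:line}
For every quaternionic line $Z=\bH^\times\cdot x$ in $\tilde X$, we have $\cR(\tilde X,Z)=\cO(\tilde X)$.
\end{theorem}

We first deduce Theorem \ref{t:main} and a corollary. Theorem \ref{t:line} is then proved in \S\S\ref{ss:twistor}--\ref{ss:extend}.

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose first that the grading is canonical. By Theorem \ref{t:action}.(iii), the component $\tilde L$ contains a quaternionic line $Z$. Restriction of formal functions from $\tilde L$ to $Z$ is injective, so $\cR(\tilde X,\tilde L)=\cO(\tilde X)$. Taking $\Gamma_L$-invariants gives (i).

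Now let the contracting action be arbitrary. By Theorems \ref{t:odaka} and \ref{t:action}, the ring $\hat\cO_{X,0}$ also carries the canonical action. Maximal tori in its pro-algebraic automorphism group are conjugate, so we may assume that the two actions commute. Each preserves the finite-dimensional weight spaces of the other, so they have the same finite vectors. Thus $X$ is itself the variety of Theorem \ref{t:odaka}. The leaves do not depend on the symplectic form, being the components of the strata defined by iterated singular loci \cite[Theorem 2.3]{Kal}.

A formal function of degree $d$ for the given action is a convergent sum of weight vectors for the canonical action. These lie in the degree-$d$ part of $\cO(\tilde X)^{\Gamma_L}$. That space is finite-dimensional, since $\cO(\tilde X)^{\Gamma_L}$ is finite over $\cO(X)$. So the sum is finite, which proves (i).

Finally, (ii) follows from (i), since $\tilde X$ is the universal cover of $\Spec\cR(X,L)=\tilde X/\Gamma_L$.
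\end{proof}

\begin{remark}\label{r:analytic}
For the canonical grading, the same proof applies to formal functions in the analytic category. Along $Z$, the homogeneous ones are algebraic, by GAGA on the thickenings of the projective curve $Z/\bC^\times$. Restriction from $\tilde L$ to $Z$ is still injective, by the identity theorem, because $\tilde X$ is locally analytically a product along $\tilde L$ (see \S\ref{ss:local}).
\end{remark}

\begin{corollary}\label{c:modules}
Let $X$ and $L$ be as in Theorem \ref{t:main}. Every $\bC^\times$-stable prime divisor of $X$ meets $L$. If $\Gamma_L=\Gamma$, then completion along $L$ is a fully faithful functor from finitely generated graded reflexive $\cO(X)$-modules to equivariant sheaves on $\hat X_L$.
\end{corollary}
\begin{proof}
Put $R=\cO(\tilde X)^{\Gamma_L}$, and view $\hat X_L$ as a formal neighborhood in $\Spec R$. A graded reflexive $R$-module $M$ is the kernel of a map of graded free modules of finite rank. By Theorem \ref{t:main} and left exactness, the homogeneous sections of its completion span $M$. Apply this to modules of homomorphisms to get the second assertion. For the first, apply it to the ideal of the preimage of the divisor: if the divisor missed $L$, this ideal would contain $1$.
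\end{proof}

\subsection{The twistor equation}\label{ss:twistor}
For a function $u$ on an open subset of $\tilde U$, with values in $\bC[z,w]_d$, consider the condition
\begin{equation}\label{e:twistor}
y\mapsto u(y)(q)\ \text{ is $I_q$-holomorphic, for every } q\in\bC^2\setminus\{0\}.
\end{equation}
This is a first-order linear system with real-analytic coefficients. Its solutions are the sections of $\cO(d)$ on the twistor space \cite{HKLR}.

Write $T_y\tilde U\otimes\bC=E\otimes\bC^2$, with $\dim E=2n$. As $q$ varies, the $(0,1)$-subspaces for $I_q$ form the subbundle $E\otimes\cO(-1)$ on $\bP^1$, with quotient $E\otimes\cO(1)$. So the $j$-th order symbol of \eqref{e:twistor}, that is, the space of possible leading Taylor terms of degree $j$ of a solution, is
\begin{equation}\label{e:symbol}
H^0\bigl(\bP^1,\Sym^jE^*\otimes\cO(d-j)\bigr).
\end{equation}
This vanishes for $j>d$. The sum of the dimensions over all $j$ is $\dim\Sym^d(\bC^{2n+2})$.

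\begin{lemma}\label{l:nomizu}
Every solution of \eqref{e:twistor} on a connected open subset extends to $\tilde U$.
\end{lemma}
\begin{proof}
The symbol of order $d+1$ vanishes at every point. So the $(d+1)$-jet of a solution is a real-analytic linear function of its $d$-jet. In other words, the $d$-jets of solutions are parallel for a real-analytic connection on the jet bundle. On a simply connected manifold, a local parallel section of such a connection extends globally, since holonomy and infinitesimal holonomy agree (\cite{Nom}, \cite[II, \S10]{KN}). The zeroth component of the extension solves \eqref{e:twistor}, by analytic continuation.
\end{proof}

The system also has an algebraic model. Consider the affine scheme of equivariant morphisms $\bC^2\to\tilde X$. Its tangent space at $\phi_y$, for $y\in\tilde U$, is the space of invariant sections of $\phi_y^*T\tilde U$ over $\bC^2\setminus\{0\}$. Differentiating $y\mapsto q\cdot y$ identifies the descent of this bundle to $\bP^1$ with $E\otimes\cO(1)$. So the tangent space is $E\otimes\bC^2=T_y\tilde U\otimes\bC$.

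Let $Q$ be the Zariski closure of $\{\phi_y\mid y\in\tilde U\}$. Since $y\mapsto\phi_y$ is real-analytic, $Q$ is irreducible. By the previous paragraph, it has dimension $4n$ and is generically a complexification of $\tilde U$. By continuity, it contains $\phi_x$ for every $x\in\tilde X$. Each evaluation map $\ev_q:Q\to\tilde X$, $q\ne0$, is dominant, and \eqref{e:twistor} becomes
\begin{equation}\label{e:twistor-alg}
\delta\bigl(u(q)\bigr)=0\ \text{ for every $q\neq0$ and every derivation $\delta$ of $\cO(Q)$ killing }\ev_q^*\cO(\tilde X).
\end{equation}
By semicontinuity, the symbols of this system at the generic point of $Q$ have dimensions at most those of \eqref{e:symbol}.

\subsection{Formal functions are algebraic}
Fix $Z=\bH^\times\cdot x$, and write $\cR=\cR(\tilde X,Z)$. It is a domain, since it embeds in $\hat\cO_{\tilde X,x}$.

\begin{lemma}\label{l:algebraic}
The ring $\cR$ is nonnegatively graded and algebraic over $\cO(\tilde X)$.
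\end{lemma}
\begin{proof}
Let $A$ be the quotient of $\hat\cO_{Q,\phi_x}$ by a minimal prime, with maximal ideal $\mfm$ and fraction field $\mathbf k$. The derivations of $\cO(Q)$ extend continuously to $A$. Their common kernel in $\mathbf k$ is $\bC$, since $A$ is finite over a power series ring in $4n$ elements of $\cO(Q)$.

For $q\neq0$, the map $\ev_q^*:\hat\cO_{\tilde X,q\cdot x}\to A$ is injective. Otherwise its image would have dimension less than $2n$. The pullbacks of a system of parameters would then have linearly dependent differentials, contradicting the dominance of $\ev_q$.

Let $F\in\cR_d$. For every $N$, the evaluation map
\[
\Spec(A/\mfm^N)\times(\bC^2\setminus\{0\})\to\tilde X
\]
factors through $\hat{\tilde X}_Z$. Pulling back $F$ and passing to the limit gives $u_F\in A\otimes\bC[z,w]_d$, with $u_F(q)=\ev_q^*F$. In particular, $u_F\neq0$ if $F\neq0$, so $d\geq0$. Also $u_F$ solves \eqref{e:twistor-alg}, and so does its product with any homogeneous polynomial in $z,w$.

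We obtain a graded linear map from $\cR\otimes\bC[z,w]$ to the solutions of \eqref{e:twistor-alg} over $\mathbf k$. It is injective. Indeed, suppose that $\sum_iP_i\,u_{F_i}=0$ with the $F_i$ linearly independent. Then $\ev_q^*(\sum_iP_i(q)F_i)=0$ for each $q\ne0$, so all $P_i(q)$ vanish.

The constants of $\mathbf k$ are $\bC$. So, by the usual Wronskian argument, solutions which are independent over $\bC$ have infinite jets which are independent over $\mathbf k$. Filtering these jets by order of vanishing and using \eqref{e:symbol}, we find
\[
\dim\bigl(\cR\otimes\bC[z,w]\bigr)_d\le\dim\Sym^d(\bC^{2n+2}).
\]
Hence $\cR$ does not contain $2n+1$ algebraically independent homogeneous elements.
\end{proof}

\subsection{Proof of Theorem \ref{t:line}}\label{ss:extend}
Let $F\in\cR_d$. By Lemma \ref{l:algebraic}, $\bC(\tilde X)(F)$ is a finite extension of $\bC(\tilde X)$. Let $X'\to\tilde X$ be the normalization in this field.

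The rings of functions on affine open subsets of $\hat{\tilde X}_Z$ are normal domains containing $\cO(\tilde X)$ and $F$. They therefore contain $\cO(X')$, and this defines a section $s:\hat{\tilde X}_Z\to X'$. For $y\in Z$, the composite
\[
\hat\cO_{\tilde X,y}\to\hat\cO_{X',s(y)}\to\hat\cO_{\tilde X,y}
\]
is the identity. The middle ring is a domain of dimension $2n$, so both maps are isomorphisms. Thus $X'\to\tilde X$ is \'etale along $s(Z)$, and $F$ is regular there.

Let $\Sigma=\{\frac12\le|q|\le2\}$. The map $q\mapsto q\cdot x$ on $\Sigma$ lifts, by $s$, to the open subset of $X'$ where the projection is \'etale and $F$ is regular. Since $\Sigma$ is compact and the action is continuous, this extends to a lift $\lambda(q,y)$ of $q\cdot y$, for all $y$ in a neighborhood of $x$. Let $B$ be a small ball in the intersection of this neighborhood with $\tilde U$, and set
\[
u(y)(q)=F(\lambda(q,y)),\qquad y\in B,\ q\in\Sigma.
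\]
As a function of $q$, this is holomorphic and satisfies the Euler equation of degree $d$. By Hartogs' theorem it lies in $\bC[z,w]_d$. As a function of $y$, it is $I_q$-holomorphic. So $u$ solves \eqref{e:twistor}, and by Lemma \ref{l:nomizu} it extends to $\tilde U$.

The function $f(y)=u(y)(1)$ is holomorphic on $\tilde U$, and $\Eu f=d\cdot f$ by analytic continuation. By normality it extends to $\tilde X$, and being homogeneous it lies in $\cO(\tilde X)_d$. Finally, $F-f$ vanishes on a nonempty classically open subset of the irreducible variety $X'$. Hence $F=f$. \qed

\subsection{Quantization}
Let $X$ be a symplectic cone whose form has degree $k>0$. Let $A_\hbar$ be a $\bC^\times$-compatible quantization in the sense of \cite{Sch}, so that $\hbar$ has degree $k$. Its completion $\hat A_{\hbar,L}$ along a leaf $L$ is an equivariant sheaf of $\hbar$-adically complete flat $\bC[\![\hbar]\!]$-algebras, which reduces modulo $\hbar$ to the structure sheaf of $\hat X_L$.

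\begin{corollary}
If $\dim L>0$ and $\Gamma_L=\Gamma$, then $(A_\hbar)_d\to H^0(\hat X_L,\hat A_{\hbar,L})_d$ is bijective for every $d$. In particular, two compatible quantizations are graded isomorphic if their completions along $L$ are.
\end{corollary}
\begin{proof}
By Theorem \ref{t:main}, the reduction of a section of degree $d$ lies in $\cO(X)_d$. Subtract a lift to $(A_\hbar)_d$, divide by $\hbar$, and repeat. After finitely many steps the degree is negative. The remainder is then divisible by every power of $\hbar$, so it vanishes. Injectivity holds because it holds modulo $\hbar$.
\end{proof}

\section{The global product decomposition}\label{s:split}
In this section all gradings are canonical, and formal neighborhoods are analytic.

\subsection{Local decompositions and their automorphisms}\label{ss:local}
Let $\dim L=2m$ and $p\in L$. By Theorems \ref{t:odaka} and \ref{t:action}, the germ $(X,p)$ is that of a cone with integer degrees and bracket of degree $-2$. Only functions of degree one contribute to the bivector at the vertex, so the bracket has rank $2m$ on them. Their Hamiltonian derivations are locally nilpotent, and so they split the cone as a graded Poisson product $\bC^{2m}\times S$. This defines the graded slice $S$. In particular, $X$ is locally analytically a product along $L$.

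Let $v_p$ be the valuation of Theorem \ref{t:odaka}.(i) at $p$. By its uniqueness, it is preserved by all automorphisms of $\hat\cO_{X,p}$. Filter the structure sheaf of $\hat X_L$ by
\[
\cF^j=\{f\mid v_p(f)\ge j\text{ for all }p\}.
\]
In a local decomposition $V\times\hat S$, with $V\subseteq L$ open, the valuation $v_p$ gives weight one to coordinates on $V$ centered at $p$. Hence
\[
\cF^j=\prod_{i\ge j}\cO_V\otimes\cO(S)_i.
\]
It follows that this filtration is preserved by every automorphism of $V\times\hat S$, and by the $\bC^\times$-action on $X$.

\begin{lemma}\label{l:ham}
Let $\delta$ be a Poisson derivation of $V\times\hat S$ which preserves the filtration and takes values in $\cF^1$. Then $\delta=\{f,-\}$ for a unique $f\in\cF^1$.
\end{lemma}
\begin{proof}
Decompose the closed form $i_\delta\omega$ as $\sum_j\beta_j$, according to the weight under $\Eu_S$. Only positive weights occur, since the component of $\delta$ along $V$ has positive weights and the form on $S$ has weight two. By Cartan's formula, $\beta_j=d(i_{\Eu_S}\beta_j/j)$ on $V\times S^\reg$. These primitives extend to $V\times S$ by normality. Uniqueness holds because the Poisson center consists of constants.
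\end{proof}

Now assume $\cO(S)_2=0$. Then $\cO(S)_1=0$ as well, so $\cF^1=\cF^3$. The algebraic group $H$ of graded Poisson automorphisms of $S$ has Lie algebra $\cO(S)_2$, by the same argument as in the lemma, so it is finite.

Let $\cG$ be the sheaf of Poisson automorphisms of $V\times\hat S$ which induce the identity on $V$. For $\alpha\in\cG$, the map $\gr\alpha$ is an $\cO_V$-linear graded Poisson automorphism of $\cO_V\otimes\cO(S)$. This is a locally constant map $V\to H$. If $\gr\alpha$ is the identity, then $\log\alpha$ converges, and Lemma \ref{l:ham} applies to it. Conversely, $\{\cF^i,\cF^j\}\subseteq\cF^{i+j-2}$, so every Hamiltonian in $\cF^3$ can be exponentiated. Thus
\begin{equation}\label{e:group}
\cG=H\ltimes\exp(\cF^3).
\end{equation}
Here $\exp(\cF^3)$ is complete for the central filtration by the subgroups $\exp(\cF^j)$, with successive quotients $\cO_V\otimes\cO(S)_j$.

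\subsection{Proof of Theorem \ref{t:split}}
(i) Expand a function of degree $d$ on $Y^\circ\times\hat S$ in a homogeneous basis of $\cO(S)$. The coefficient of a basis element of degree $j$ is a holomorphic function of degree $d-j$ on $Y^\circ$. It extends to $Y$, so it is regular, and it vanishes if $j>d$. Thus the homogeneous functions on $\mfX$ span $\cO(Y)\otimes\cO(S)$.

The finite group $G=\pi_1(L)$ acts on $\mfX$ by graded Poisson automorphisms, with quotient $\hat X_L$. By Theorem \ref{t:main} and Remark \ref{r:analytic},
\[
\bigl(\cO(Y)\otimes\cO(S)\bigr)^G\cong\cO(\tilde X)^{\Gamma_L}.
\]
A nontrivial symplectic automorphism of finite order fixes no divisor pointwise. So $Y\times S\to\tilde X/\Gamma_L$ is finite and \'etale in codimension one. Passing to universal covers gives $Y\times\tilde S\cong\tilde X$.

(ii) The variety $Y$ is an affine symplectic singularity, so it is Stein and Cohen-Macaulay. The complement of $Y^\circ$ has codimension at least four. By Scheja's extension theorem \cite{Sj},
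\[
H^1(Y^\circ,\cO)=H^1(Y,\cO)=0
\]
in the analytic category.

The local Poisson isomorphisms between $\mfX$ and $Y^\circ\times\hat S$ which induce the identity on $Y^\circ$ form a $\cG$-torsor on $Y^\circ$. Since $Y^\circ$ is simply connected, \eqref{e:group} reduces it to a torsor under $\exp(\cF^3)$. The obstruction to lifting a section modulo $\exp(\cF^j)$ to one modulo $\exp(\cF^{j+1})$ lies in $H^1(Y^\circ,\cO)\otimes\cO(S)_j=0$. In the limit, we obtain a Poisson isomorphism $\mfX\cong Y^\circ\times\hat S$.

It remains to make this isomorphism equivariant. Both $\Eu_X$ and $\Eu_Y+\Eu_S$ preserve the filtration and give $\omega$ weight two, and they agree on $Y^\circ$. By Lemma \ref{l:ham},
\[
\Eu_X=\Eu_Y+\Eu_S+\{f,-\}
\]
for a global section $f$ of $\cF^3$. Suppose that $f$ has leading term $f_j\in\cO(Y^\circ)\otimes\cO(S)_j$, where $j\ge3$. Conjugation by $\exp\{b,-\}$, for $b$ in the same space, changes $f$ by $\pm(\Eu_Y+j-2)b$ modulo $\cF^{j+1}$. Since $f_j$ extends holomorphically to the cone $Y$, the equation $(\Eu_Y+j-2)b=f_j$ has the solution
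\[
b(y)=\int_0^1t^{\,j-3}f_j(t\cdot y)\,dt.
\]
So we can remove $f$ one order at a time, and the product of the automorphisms used converges. Afterwards $\Eu_X=\Eu_Y+\Eu_S$, as desired. \qed

\end{document}
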